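\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[subsection]
\numberwithin{equation}{subsection}

\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}

\title[On the presentation of orbispaces]{On the presentation of orbispaces as global quotients:\\ the algebraic case and the Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Orbispace. Global quotient. Brauer group}

\begin{abstract}
Every compact orbispace is a global quotient. We show that the algebraic counterpart of this theorem is false: there is a normal, proper Deligne--Mumford stack which is not a global quotient. The stack is a gerbe over a normal, proper variety $X$. Its class is a torsion element of $H^2(X,\mathbb G_m)$ which does not come from an Azumaya algebra, so Grothendieck's question on the Brauer group has a negative answer for proper varieties. Without normality there is an example of dimension three.
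\end{abstract}

\maketitle

\section{Introduction}

In \cite{C}, W.~Chen built a homotopy theory for the maps of orbispaces which are injective on isotropy groups, now called representable maps. He also gave a theory of cell complexes to serve as a basis for obstruction theory. The basic existence question for representable maps is the presentation problem. An orbispace is the quotient of a space by $U(r)$ exactly when it has a representable map to $[\mathrm{pt}/U(r)]$, that is, a vector bundle of rank $r$ on which all isotropy groups act faithfully. Pardon \cite{P} proved, by induction over cells, that every compact orbispace has such a bundle. For smooth orbifolds, Becerra and Lupercio \cite{BL} recently gave a second proof, with explicit ranks.

Many of the orbispaces that occur in geometry, such as moduli spaces, are algebraic and singular, and for them one needs an algebraic presentation. This leads to the following question.

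\vspace{2mm}
{\em Is every separated Deligne--Mumford stack of finite type over a field a global quotient?}
\vspace{2mm}

The question goes back to Edidin, Hassett, Kresch and Vistoli \cite{EHKV}. The introduction of \cite{P} points out that the topological theorem does not decide it, and the 2026 survey of Alper and Halpern-Leistner lists it as open \cite[Question 2.1]{AHL}. It is closely tied to an older problem. For a scheme $X$, let $\Br(X)$ be the group of classes of Azumaya algebras, regarded as a subgroup of $\Br'(X)=H^2(X,\mathbb G_m)_{\rm tors}$. Grothendieck \cite{Gr} asked whether $\Br(X)=\Br'(X)$. By \cite[Theorem 3.6]{EHKV}, a $\mu_n$-gerbe over a noetherian scheme $X$ is a global quotient if and only if its class in $\Br'(X)$ lies in $\Br(X)$.

Several positive results are known. The equality $\Br=\Br'$ holds for quasi-projective schemes by a theorem of Gabber (cf.\ \cite{dJ}). It holds for normal separated surfaces by Schr\"oer \cite{Sch}, and for all reduced separated surfaces by Mathur \cite{M}. A smooth separated Deligne--Mumford stack over $\CC$ is a global quotient if its generic isotropy is trivial \cite{EHKV}, or if its coarse space is quasi-projective \cite{KV}. On the negative side, \cite{EHKV} gives a normal surface with $\Br\neq\Br'$, but that surface is not separated. We know of no earlier separated example.

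The purpose of this paper is to answer both questions in the negative, for proper stacks and proper varieties.

\vspace{2mm}
\noindent{\bf Convention}\hspace{1.5mm}
We fix an algebraically closed field $k$ and an integer $n\geq 2$ invertible in $k$. Schemes and stacks are of finite type over $k$. A variety is an integral separated scheme. Cohomology is \'etale, and $\CH_2(X)_\QQ$ is the group of 2-cycles modulo rational equivalence, with rational coefficients. A global quotient is a stack of the form $[Z/GL_r]$, where $Z$ is an algebraic space. Such a stack carries a vector bundle on which the isotropy groups act faithfully, namely the one associated with the standard representation.
\vspace{2mm}

Our main results are the following.

\begin{thm}\label{thm:stack}
There are a normal, proper, rational variety $X$ of dimension $7$ and a $\mu_n$-gerbe $\X\rightarrow X$ such that $\mu_n$ acts trivially on every vector bundle over $\X$. In particular, $\X$ is a normal, proper Deligne--Mumford stack which is not a global quotient.
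\end{thm}

\begin{thm}\label{thm:brauer}
Let $\alpha\in\Br'(X)$ be the class of the gerbe $\X$.
\begin{itemize}
\item[(1)] The image of $\alpha$ in $\Br'(X)/\Br(X)$ has order $n$.
\item[(2)] There is a reduced closed subscheme $X'\subset X$ of dimension $3$ such that the image of $\alpha|_{X'}$ in $\Br'(X')/\Br(X')$ has order $n$.
\end{itemize}
\end{thm}

By the results on surfaces quoted above, the dimension in (2) is the least possible. We do not know the least dimension of a normal example. The variety $X$ is singular, and we make no claim about smooth varieties.

\begin{coro}\label{coro}
\begin{itemize}
\item[(1)] There is a normal, proper Deligne--Mumford stack with trivial generic isotropy which is not a global quotient.
\item[(2)] For $k=\CC$, the compact orbispace $\X^{\rm an}$ has a continuous representable map to $[\mathrm{pt}/GL_r(\CC)]$ for some $r$, but it has no holomorphic one for any $r$.
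\end{itemize}
\end{coro}

Thus the obstruction is invisible to homotopy theory. It comes from Bogomolov's inequality \cite{Bo}. Recall that a vector bundle on a projective variety is {\em numerically flat} if both it and its dual are nef. Such a bundle is trivial on every smooth rational curve. The first half of the paper produces a threefold on which very little is needed to force a bundle to be numerically flat.

\begin{prop}\label{prop:T}
There are a smooth projective threefold $T$, an ample divisor $A$ on $T$, and disjoint smooth rational curves $C_1,\dots,C_{300}\subset T$ with the following property. If a vector bundle $F$ on $T$ is trivial on each $C_j$ and satisfies $\ch_2(F)\cdot A=0$, then $F$ is numerically flat.
\end{prop}

The curves $C_j$ have negative normal bundles, so they can be contracted. The second half of the paper maps $T$ to a variety in such a way that both hypotheses hold for every bundle pulled back from it.

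\begin{prop}\label{prop:X}
There are a normal, proper, rational variety $X$ of dimension $7$, a morphism $g:T\rightarrow X$ and a class $\beta\in H^2(X,\mu_n)$ such that
\begin{itemize}
\item[(1)] $g$ maps each $C_j$ to a point;
\item[(2)] $g_\ast[A]=0$ in $\CH_2(X)_\QQ$;
\item[(3)] $g^\ast\beta$ is the Kummer class of a line bundle on $T$ which has degree $1$ on some smooth rational curve.
\end{itemize}
\end{prop}

Two ideas are borrowed from earlier work. Proper varieties on which an effective cycle is equivalent to zero go back to Hironaka (cf.\ \cite[Appendix B, Example 3.4.1]{H}), and the relations in \S 3.3 are obtained in the spirit of his example. Voisin \cite{V} showed that certain complex tori have too few vector bundles, by passing from the vanishing of Chern classes to flatness. On her tori every bundle is semistable, because there are no line bundles of nonzero degree. On a projective threefold semistability is not automatic, and the main point of \S 2 is to deduce it from triviality on contractible curves.

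The paper is divided as follows.
\begin{itemize}
\item[\S 2.1] A criterion for numerical flatness.
\item[\S 2.2] The threefold $T$.
\item[\S 3.1] A local contraction.
\item[\S 3.2] Construction of the variety $X$.
\item[\S 3.3] Surface classes and the class $\beta$.
\item[\S 3.4] Vector bundles on the gerbe.
\end{itemize}

\section{Flatness via contractible curves}

\subsection{A criterion for numerical flatness}

Let $V$ be a smooth projective threefold and $B$ an ample $\QQ$-divisor on $V$. Let $N^1(V)$ be the real vector space of divisors modulo numerical equivalence. By the Hodge index theorem, the form
$$
q(\delta,\delta')=\delta\cdot\delta'\cdot B
$$
on $N^1(V)$ has signature $(1,\dim N^1(V)-1)$.

The slope of a torsion-free sheaf $G$ of rank $r$ is $c_1(G)\cdot B^2/r$. In characteristic $p>0$, the sheaf is called strongly semistable if all its Frobenius pull-backs are slope semistable. In characteristic $0$ we use the term as a synonym for slope semistable. We shall use three known theorems.

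\begin{itemize}
\item[(a)] In characteristic $p>0$, every torsion-free sheaf has an iterated Frobenius pull-back whose Harder--Narasimhan factors are strongly semistable (Langer \cite[Theorem 2.7]{L1}).
\item[(b)] If $G$ is torsion-free of rank $r$ and strongly semistable, then
$$2\ch_2(G)\cdot B\leq c_1(G)^2\cdot B/r.$$
This is Bogomolov's inequality (\cite{Bo}, \cite[Theorem 3.2]{L1}).
\item[(c)] A strongly semistable vector bundle $F$ with $c_1(F)\cdot B^2=\ch_2(F)\cdot B=0$ is numerically flat (Langer \cite[Proposition 5.1]{L2}; over $\CC$, cf.\ Simpson \cite[Theorem 2]{Si}).
\end{itemize}

We also need a standard inequality for Lorentzian forms.

\begin{lem}\label{lem:lorentz}
Let $u,v\in N^1(V)$ satisfy $q(u,u)>0$, $q(v,v)>0$ and $q(u,v)>0$. Then for every $\delta\neq 0$,
$$
q(u,v)\,q(\delta,\delta)<2\,q(u,\delta)\,q(v,\delta).
$$
\end{lem}

\begin{proof}
We may assume $q(u,u)=1$. The form $\langle\,,\rangle=-q$ is positive definite on $u^\perp$. Write $\delta=au+x$ and $v=bu+y$ with $x,y\in u^\perp$. The hypotheses give $b>|y|$. The right side of the inequality minus the left side is
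$$
b(a^2+|x|^2)-2a\langle x,y\rangle\geq (b-|y|)(a^2+|x|^2)>0.\qedhere
$$
\end{proof}

\begin{lem}\label{lem:criterion}
Let $D_1,\dots,D_s\subset V$ be smooth surfaces, each a $\PP^1$-bundle over a curve. Let $f_j$ be the class of a fiber of $D_j$, and set $\xi=\sum_j f_j$. Define $\eta\in N^1(V)$ by
$$
q(\eta,\delta)=\delta\cdot\xi,\quad\forall\,\delta\in N^1(V),
$$
and suppose that $q(\eta,\eta)>0$. Let $F$ be a vector bundle on $V$ which is trivial on all fibers of all $D_j$ and satisfies $\ch_2(F)\cdot B=0$. Then $F$ is numerically flat.
\end{lem}

\begin{proof}
In characteristic $p$, the hypotheses on $F$ are preserved by Frobenius pull-back, and $F$ is numerically flat if a Frobenius pull-back is. So by (a) we may assume, in any characteristic, that the factors $G_i=F_i/F_{i-1}$ of the Harder--Narasimhan filtration
$$
0=F_0\subset F_1\subset\cdots\subset F_l=F
$$
are strongly semistable. Let $r_i$ be the rank of $G_i$. Set $\delta_i=c_1(G_i)/r_i$ and $\nu_i=q(B,\delta_i)$, so that $\nu_1>\cdots>\nu_l$ are the slopes.

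We first show that
\begin{equation}\label{eq:sub}
c_1(F_i)\cdot\xi\leq 0\ \mbox{ for all } i,\qquad c_1(F)\cdot\xi=0.
\end{equation}
The equality is clear. Let $\rho$ be the rank of $F_i$. The inclusion of $F_i$ induces a map from the line bundle $\det F_i$ to $\Lambda^\rho F$. Since $F/F_i$ is torsion-free, it is locally free at the generic point of the divisor $D_j$. Hence the map does not vanish identically on $D_j$, and its restriction to a general fiber of $D_j$ is a nonzero map from a line bundle to a trivial bundle. Thus $c_1(F_i)\cdot f_j\leq 0$, which proves \eqref{eq:sub}.

Summation by parts now gives
\begin{equation}\label{eq:abel}
\sum_{i=1}^l r_i\nu_i\,(\delta_i\cdot\xi)
=\sum_{i=1}^{l-1}(\nu_i-\nu_{i+1})\,c_1(F_i)\cdot\xi\leq 0.
\end{equation}
Since $q(B,\eta)=B\cdot\xi>0$, Lemma \ref{lem:lorentz} applies with $u=B$ and $v=\eta$. Using (b), then Lemma \ref{lem:lorentz}, then \eqref{eq:abel}, we obtain
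$$
0=2\ch_2(F)\cdot B\leq\sum_i r_i\,q(\delta_i,\delta_i)
\leq\frac{2}{B\cdot\xi}\sum_i r_i\nu_i\,(\delta_i\cdot\xi)\leq 0.
$$
So equality holds throughout. The inequality in Lemma \ref{lem:lorentz} is strict, hence $\delta_i=0$ for all $i$. All slopes are then $0$, so $l=1$. Thus $F$ is strongly semistable of slope $0$, and it is numerically flat by (c).
\end{proof}

\subsection{The threefold $T$}

Let $T_0=\PP^1\times\PP^1\times\PP^1$. Let $h_1,h_2,h_3$ be the classes of the fibers of the three projections, and set $H=h_1+h_2+h_3$. Choose disjoint sets $S',S''\subset\PP^1$ of $10$ points each, and put $S=S'\cup S''$. Consider the $300$ lines
$$
\begin{array}{ll}
\PP^1\times\{y\}\times\{z\}, & y\in S',\ z\in S'',\\
\{x\}\times\PP^1\times\{z\}, & z\in S',\ x\in S'',\\
\{x\}\times\{y\}\times\PP^1, & x\in S',\ y\in S''.
\end{array}
$$
They are pairwise disjoint. Call them $L_1,\dots,L_{300}$. On each $L_j$ choose two distinct points $p_j,p_j'$ of the grid $S^3$.

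Let $T$ be the blow-up of $T_0$ at these $600$ points. Denote by $e_j,e_j'$ the exceptional planes, by $E$ their sum, and by $C_j$ the strict transform of $L_j$. The normal bundle of $L_j$ is trivial, so that of $C_j$ is $\OO(-2)^{\oplus 2}$. We use the same letter for a divisor class and its pull-backs, and we set
\begin{equation}\label{eq:A}
A=21H-E.
\end{equation}

\begin{lem}
The divisor $A$ is ample on $T$.
\end{lem}

\begin{proof}
The grid $S^3$ is cut out by three forms of degree $20$, one in each variable. So the members of $|20H|$ through $S^3$ have no other common point. Given an irreducible curve $\Gamma\subset T_0$, one of these members does not contain $\Gamma$, whence
$$20H\cdot\Gamma\geq\sum_{p\in S^3}\operatorname{mult}_p\Gamma.$$
Also $-E$ is positive on curves in the exceptional planes. Thus $20H-E$ is nef. On the other hand, $aH-E$ is ample for $a\gg 0$. The class $A$ lies in the interior of the segment joining these two classes, so it is ample.
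\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:T}}
\vspace{1.5mm}

Let $V$ be the blow-up of $T$ along the curves $C_j$. Let $D_j$ be the exceptional divisors and $D=\sum_jD_j$. Since the normal bundle of $C_j$ is $\OO(-2)^{\oplus 2}$, we have $D_j\cong C_j\times\PP^1$. We regard $D_j$ as ruled by the curves $f_j=C_j\times\{\mathrm{pt}\}$. These map isomorphically onto $C_j$ and satisfy $D_j\cdot f_j=-2$.

The classes $h_i$, the classes $e\in\{e_j,e_j'\}$ and the classes $D_j$ form a basis of $N^1(V)$. For $\xi=\sum_jf_j$ we have
\begin{equation}\label{eq:xi}
h_i\cdot\xi=100,\qquad e\cdot\xi=1,\qquad D_j\cdot\xi=-2.
\end{equation}
For small rational $\epsilon>0$ the divisor $B_\epsilon=A-\epsilon D$ is ample on $V$. Set $q_\epsilon(\delta,\delta')=\delta\cdot\delta'\cdot B_\epsilon$. At $\epsilon=0$, the only nonzero values of this form on the basis are
$$
q_0(h_i,h_{i'})=21\ \ (i\neq i'),\qquad q_0(e,e)=-1,\qquad q_0(D_j,D_j)=-A\cdot C_j=-19.
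$$
So $q_0$ is nondegenerate. By \eqref{eq:xi}, the class dual to $\xi$ under $q_0$ is
$$
\eta_0=\frac{50}{21}H-E+\frac{2}{19}D,
$$
and
$$
q_0(\eta_0,\eta_0)=\eta_0\cdot\xi=\frac{5000}{7}-600-\frac{1200}{19}=\frac{6800}{133}>0.
$$
The class $\eta_\epsilon$ dual to $\xi$ under $q_\epsilon$ depends continuously on $\epsilon$ near $0$. Hence $q_\epsilon(\eta_\epsilon,\eta_\epsilon)>0$ for small $\epsilon>0$. Fix such an $\epsilon$ for which $B_\epsilon$ is ample.

Now let $F$ be as in the proposition, and let $F_V$ be its pull-back to $V$. Then $F_V$ is trivial on the curves $f_j$. Since $D_j$ maps to a curve in $T$, the projection formula gives
$$\ch_2(F_V)\cdot B_\epsilon=\ch_2(F)\cdot A=0.$$
By Lemma \ref{lem:criterion}, $F_V$ is numerically flat. So is $F$, because $V\rightarrow T$ is surjective.
\hfill$\Box$

\section{The variety and the gerbe}

\subsection{A local contraction}

The variety $X$ will be obtained from a smooth projective variety by contracting several disjoint subvarieties. Each contraction exists Zariski locally, by the next lemma, and for this reason $X$ is a scheme. We consider two kinds of triples $(Z,\Lambda,N)$, where $\Lambda\subset Z$ is a finite set and $N$ is an ample line bundle on $Z$.

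\begin{itemize}
\item[(I)] $Z=\PP^1$, $\Lambda$ consists of $r\geq 1$ points, and $N=\OO(r)$.
\item[(II)] $Z=\PP^1\times\PP^1$, $\Lambda$ consists of two points of the diagonal, and $N=\OO(1,1)$.
\end{itemize}

In both cases $I_\Lambda\otimes N$ is globally generated. In case (II) we may take $\Lambda=\{(0,0),(\infty,\infty)\}$, and the generators are then $s_0t_1$ and $s_1t_0$ in homogeneous coordinates. They span the pencil of $(1,1)$-curves through $\Lambda$, which contains the diagonal. A member of the pencil is either a smooth rational curve through both points, or a union of two lines, each passing through one of the points.

\begin{lem}\label{lem:contract}
Let $U$ be a smooth affine variety of positive dimension and $u\in U$. Let $W$ be the blow-up of $Z\times U$ at $\Lambda\times\{u\}$, and let $\tilde Z$ be the strict transform of $Z\times\{u\}$. Then there is a proper birational morphism from $W$ onto a normal variety which is an isomorphism outside $\tilde Z$ and whose nontrivial fibers are
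\begin{itemize}
\item the curve $\tilde Z$, in case {\em (I)};
\item the strict transforms of the members of the pencil, in case {\em (II)}.
\end{itemize}
\end{lem}

\begin{proof}
Let $E_W$ be the exceptional divisor. The ideal of $\Lambda\times\{u\}$, twisted by $N$, is generated by the sections of $I_\Lambda\otimes N$ together with the products of sections of $N$ and functions on $U$ vanishing at $u$. Hence $N(-E_W)$ is globally generated, and it defines a proper morphism $W\rightarrow\PP^M\times U$ for some $M$. We take its Stein factorization. This has a normal target and connected fibers, and it contracts exactly the complete curves on which $N(-E_W)$ has degree $0$.

An irreducible complete curve in $W$ lies over a point of $U$. So it lies in some $Z\times\{u'\}$ with $u'\neq u$, or in $E_W$, or in $\tilde Z$. The bundle $N(-E_W)$ is ample on $Z\times\{u'\}$ and on $E_W$. On $\tilde Z$ it is trivial in case (I), and in case (II) it is the pull-back of $\OO(1)$ under the pencil $\tilde Z\rightarrow\PP^1$. This determines the fibers. The morphism is an isomorphism outside $\tilde Z$ by Zariski's main theorem.
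\end{proof}

\subsection{Construction of the variety $X$}

Set $m=n+1$ and
$$Q=T_0\times T_0=\PP^1_1\times\cdots\times\PP^1_6.$$
We regard $Q\times\PP^1$ as a constant family over $\PP^1$, and we shall modify $31$ of its fibers. For each ordered pair $(a,b)$ of distinct indices in $\{1,\dots,6\}$, choose a point $t_{ab}\in\PP^1\setminus\{0,\infty\}$, all $30$ of these being distinct.

\vspace{1.5mm}
{\em The fiber over $t_{ab}$.} Write $Q=\PP^1_a\times\PP^1_b\times Q_{ab}$, where $Q_{ab}$ is the product of the other four factors. Choose distinct points $x_1,\dots,x_m\in\PP^1_a$ and a point $y\in\PP^1_b$. The {\em centers} in this fiber are the $m$ subvarieties $\{(x_i,y)\}\times Q_{ab}$. The {\em marked subvarieties} are
$$
\PP^1_a\times\{y\}\times Q_{ab}\qquad\mbox{and}\qquad\{x_i\}\times\PP^1_b\times Q_{ab},\quad 1\leq i\leq m.
$$

{\em The fiber over $0$.} The centers in this fiber are the $600$ points $(p_j,p_j)$ and $(p_j',p_j')$ of $T_0\times T_0$. The marked subvarieties are the $300$ pairwise disjoint surfaces $Z_j=L_j\times L_j$.
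\vspace{1.5mm}

Let $Y$ be the blow-up of $Q\times\PP^1$ along all the centers. It is a smooth, projective, rational variety of dimension $7$. Let $K_\lambda\subset Y$ be the strict transforms of the marked subvarieties. They are pairwise disjoint, because the two lines $\PP^1_a\times\{y\}$ and $\{x_i\}\times\PP^1_b$ are separated by blowing up their common point.

Each $K_\lambda$ has an open neighborhood $Y_\lambda$ with a contraction $\pi_\lambda:Y_\lambda\rightarrow X_\lambda$ furnished by Lemma \ref{lem:contract}. Indeed, over a neighborhood of $t_{ab}$, the variety $Y$ is the product of $Q_{ab}$ with the blow-up of $\PP^1_a\times\PP^1_b\times\PP^1$ at $m$ points. We apply case (I) in this threefold and take the product with $Q_{ab}$:
\begin{itemize}
\item for $\PP^1_a\times\{y\}$, we take $r=m$ and let $U$ be a small affine neighborhood of $(y,t_{ab})$;
\item for $\{x_i\}\times\PP^1_b$, we take $r=1$ and let $U$ be a small affine neighborhood of $(x_i,t_{ab})$ which omits the other points $(x_{i'},t_{ab})$.
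\end{itemize}
The surface $Z_j\times\{0\}$ is a fiber of a projection $Q\times\PP^1\rightarrow(\PP^1)^4\times\PP^1$. Here we apply case (II), with $U$ an affine neighborhood of the image point which omits the images of all other centers.

After removing the other $K_{\lambda'}$ from $Y_\lambda$, and their images from $X_\lambda$, we may assume that $Y_\lambda$ meets none of them. Set $Y^\circ=Y\setminus\bigcup_\lambda K_\lambda$. We define $X$ by gluing each $X_\lambda$ to $Y^\circ$ along the open set $Y_\lambda\setminus K_\lambda$. The maps $\pi_\lambda$ glue to a morphism
$$
\pi:Y\rightarrow X.
$$

\begin{lem}\label{lem:X}
The scheme $X$ is a normal, proper, rational variety of dimension $7$. Each fiber of $\pi$ over a closed point is, as a set, a point, a smooth rational curve, or two smooth rational curves meeting at one point.
\end{lem}

\begin{proof}
By construction $X$ is integral, normal and of finite type, and $\pi$ is birational and surjective. The morphism $\pi$ is proper, since it is proper over $Y^\circ$ and over each $X_\lambda$. The diagonal of $X$ is the image of the diagonal of $Y$ under the closed map $\pi\times\pi$, so $X$ is separated. It is then proper, being the image of $Y$. The fibers are given by Lemma \ref{lem:contract}.
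\end{proof}

Embed $T_0$ as the diagonal in the fiber $Q\times\{0\}$. The centers in this fiber are exactly the points $p_j,p_j'$ of $T_0$, so the strict transform of $T_0$ in $Y$ is $T$. Each of $e_j,e_j'$ becomes a linear plane in an exceptional divisor $\PP^6$ of $Y$. We define
$$
g=\pi|_T:T\rightarrow X.
$$

\subsection{Surface classes and the class $\beta$}

The fiber $Q\times\{\infty\}$ has not been modified, so we may regard it as a subvariety of $X$. For an irreducible surface $\Sigma\subset Q$, let $\langle\Sigma\rangle\in\CH_2(X)_\QQ$ be the class of $\Sigma\times\{\infty\}$. It depends only on the class of $\Sigma$ in $\CH_2(Q)$.

Let $W_\Sigma\subset Y$ be the strict transform of $\Sigma\times\PP^1$. The fibers of $W_\Sigma\rightarrow\PP^1$ are rationally equivalent cycles. Hence
\begin{equation}\label{eq:special}
\langle\Sigma\rangle=\pi_\ast[(W_\Sigma)_t],\quad\forall\,t\in\PP^1.
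\end{equation}
Recall that $\pi_\ast$ sends a surface to $0$ when its image is a curve or a point.

\begin{lem}\label{lem:null}
For every surface $\Sigma\subset Q$, we have $\langle\Sigma\rangle=0$.
\end{lem}

\begin{proof}
The group $\CH_2(Q)$ is generated by the coordinate surfaces $\PP^1_a\times\PP^1_c\times\{\mathrm{pt}\}$. Let $s_{ac}$ be their classes in $\CH_2(X)_\QQ$. Fix three distinct indices $a,b,c$, and let $\gamma\subset Q_{ab}$ be a line in the direction $c$. Let $\ell_i$ be a line in the exceptional plane over the point $(x_i,y,t_{ab})$ of $\PP^1_a\times\PP^1_b\times\PP^1$. The class of $\ell_i\times\gamma$ does not depend on the choice of $\ell_i$.

We apply \eqref{eq:special} at $t=t_{ab}$. First take $\Sigma=\PP^1_a\times\{y\}\times\gamma$. Near $t_{ab}$, the threefold $W_\Sigma$ is the product of $\gamma$ with the surface $\PP^1_a\times\PP^1$ blown up at $m$ points of one fiber. So its fiber over $t_{ab}$ is the strict transform of $\Sigma$ plus $\sum_i\ell_i\times\gamma$. The strict transform is contracted to a curve by $\pi$. Therefore
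$$
s_{ac}=\sum_{i=1}^m\pi_\ast[\ell_i\times\gamma].
$$
Next take $\Sigma=\{x_i\}\times\PP^1_b\times\gamma$. The same argument, with one point in place of $m$, gives
$$
s_{bc}=\pi_\ast[\ell_i\times\gamma],\quad 1\leq i\leq m.
$$
Thus $s_{ac}=m\,s_{bc}$. The fiber over $t_{ba}$ gives $s_{bc}=m\,s_{ac}$ in the same way. Hence $(m^2-1)s_{ac}=0$, and so $s_{ac}=0$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:X}}
\vspace{1.5mm}

We take $X$ and $g$ as in \S 3.2.

(1) The curve $C_j\subset T$ is the strict transform of the diagonal of $Z_j=L_j\times L_j$. The diagonal is a member of the pencil in case (II), so $\pi$ contracts $C_j$.

\vspace{1.5mm}
(2) We apply \eqref{eq:special} at $t=0$. First let $\Sigma\subset T_0\subset Q$ be a fiber of the $i$-th projection of $T_0$ which contains none of the points $p_j,p_j'$. Then $(W_\Sigma)_0$ is the surface $\Sigma\subset T$, whose class is $h_i$. So $g_\ast[h_i]=\langle\Sigma\rangle=0$ by Lemma \ref{lem:null}.

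Next let $\Sigma=Z_j$. Near $t=0$, the threefold $W_\Sigma$ is the blow-up of $Z_j\times\PP^1$ at two points of the fiber over $0$. That fiber becomes the strict transform of $Z_j$ plus the two exceptional planes, each with multiplicity one. The strict transform is contracted to a curve by $\pi$. The two planes are linear planes in the same two copies of $\PP^6$ as $e_j$ and $e_j'$, so they are rationally equivalent to $e_j$ and $e_j'$. Therefore
$$g_\ast[e_j+e_j']=\langle Z_j\rangle=0.$$
By \eqref{eq:A}, we conclude that $g_\ast[A]=0$.

\vspace{1.5mm}
(3) Let $E_Y$ be the sum of all exceptional divisors of $Y\rightarrow Q\times\PP^1$, and set
$$
P=\OO_Q(1,1,1,1,1,1)\otimes\OO_Y(-E_Y).
$$
The irreducible curves contracted by $\pi$ are of four kinds, and the degree of $P$ on them is as follows.
$$
\begin{array}{ll}
\mbox{a line through $m$ centers, over $t_{ab}$:} & 1-m=-n,\\
\mbox{a line through one center, over $t_{ab}$:} & 1-1=0,\\
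\mbox{a $(1,1)$-curve through two centers, over $0$:} & 2-2=0,\\
\mbox{a line through one center, over $0$:} & 1-1=0.
\end{array}
$$
All of these are divisible by $n$.

By Lemma \ref{lem:X} and proper base change, we have $\pi_\ast\mu_n=\mu_n$ and $R^1\pi_\ast\mu_n=0$. So the Leray spectral sequence gives an exact sequence
$$
0\rightarrow H^2(X,\mu_n)\rightarrow H^2(Y,\mu_n)\rightarrow H^0(X,R^2\pi_\ast\mu_n).
$$
The stalk of $R^2\pi_\ast\mu_n$ at a closed point is a sum of copies of $\ZZ/n$, one for each irreducible curve in the fiber. The Kummer class of $P$ maps to the degrees of $P$ on these curves, modulo $n$. Thus its image vanishes at every closed point, and so it is zero. Hence the Kummer class of $P$ equals $\pi^\ast\beta$ for a class $\beta\in H^2(X,\mu_n)$.

Finally, $g^\ast\beta$ is the Kummer class of $P|_T$, and $P$ has degree $1$ on a line in the plane $e_1$.
\hfill$\Box$

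\subsection{Vector bundles on the gerbe}

We recall some standard facts about a $\mu_n$-gerbe $\mathcal G$ over a scheme $R$ (cf.\ \cite[\S 3]{EHKV}, \cite[\S 3.1]{Li}).

\begin{itemize}
\item Every vector bundle on $\mathcal G$ splits as $\bigoplus_{d\in\ZZ/n}\E_d$, where $\mu_n$ acts on $\E_d$ with weight $d$. Bundles of weight $0$ are pull-backs from $R$.
\item Let $\alpha\in\Br'(R)$ be the class of $\mathcal G$. Then $d\alpha\in\Br(R)$ if and only if $\mathcal G$ has a vector bundle of weight $d$ whose rank is everywhere positive.
\item If the class of $\mathcal G$ in $H^2(R,\mu_n)$ is the Kummer class of a line bundle $P$, then $\mathcal G$ is the gerbe of $n$-th roots of $P$. It carries a line bundle $M$ of weight $1$ with $M^{\otimes n}\cong P$.
\end{itemize}

\begin{lem}\label{lem:weight}
Let $R$ be a proper scheme. Suppose that $g:T\rightarrow R$ and $\beta\in H^2(R,\mu_n)$ satisfy conditions {\em (1)--(3)} of Proposition \ref{prop:X}, with $R$ in place of $X$. Let $\mathcal G$ be the gerbe with class $\beta$. If $\E$ is a vector bundle of weight $d$ on $\mathcal G$ which has positive rank over $g(T)$, then $n$ divides $d$.
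\end{lem}

\begin{proof}
The bundle $\E^{\otimes n}$ has weight $0$, so it is the pull-back of a vector bundle $F_R$ on $R$. Set $F=g^\ast F_R$. By (1), $F$ is trivial on each $C_j$. By (2) and the projection formula,
$$
\ch_2(F)\cdot A=\deg\big(\ch_2(F_R)\cap g_\ast[A]\big)=0.
$$
So $F$ is numerically flat by Proposition \ref{prop:T}.

Let $P$ be the line bundle on $T$ and $\ell\cong\PP^1$ the curve given by (3). The pull-back of $\mathcal G$ to $T$ is the gerbe of $n$-th roots of $P$. On it, the pull-back of $\E$ has the form $G\otimes M^{\otimes d}$, where $G$ is a nonzero vector bundle on $T$. Hence
$$
F\cong G^{\otimes n}\otimes P^{\otimes d}.
$$
Let $\OO(c)$ be a direct summand of $G|_\ell$. Then $\OO(nc+d)$ is a direct summand of $F|_\ell$. But $F|_\ell$ is trivial, so $nc+d=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:stack}}
\vspace{1.5mm}

Let $X$ and $\beta$ be as in Proposition \ref{prop:X}, and let $\X$ be the gerbe with class $\beta$. It is \'etale locally isomorphic to the product of $X$ with $B\mu_n$, so it is a normal, proper Deligne--Mumford stack. Since $X$ is connected, each weight component of a vector bundle on $\X$ has constant rank. By Lemma \ref{lem:weight}, the components of nonzero weight vanish. Thus $\mu_n$ acts trivially on every vector bundle over $\X$, and $\X$ is not a global quotient.
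\hfill$\Box$

\vspace{2.5mm}
\noindent{\bf Proof of Theorem \ref{thm:brauer}}
\vspace{1.5mm}

(1) We have $n\alpha=0$. If $d\alpha\in\Br(X)$, then $\X$ has a nonzero vector bundle of weight $d$, and $n$ divides $d$ by Lemma \ref{lem:weight}.

(2) Represent $A$ by a divisor on $T$. By Proposition \ref{prop:X} (2), a positive multiple of the cycle $g_\ast A$ is a sum of divisors of rational functions on finitely many three-dimensional subvarieties of $X$. Let $X'$ be the union of these subvarieties and $g(T)$, with the reduced structure. Then $g$ factors through $X'$, and $g_\ast[A]=0$ in $\CH_2(X')_\QQ$. So Lemma \ref{lem:weight} applies to $X'$ and $\beta|_{X'}$, and we conclude as in (1).
\hfill$\Box$

\vspace{2.5mm}
\noindent{\bf Proof of Corollary \ref{coro}}
\vspace{1.5mm}

(1) The stack $\X\times_XY$ is the gerbe of $n$-th roots of $P$. Let $\mathcal M$ be the push-forward to $\X$ of its line bundle $M$. It is a coherent sheaf, and over $Y^\circ\subset X$ it is a line bundle of weight $1$. So $\PP(\mathcal M\oplus\OO)\rightarrow\X$ is a $\PP^1$-bundle over $Y^\circ$, and $\mu_n$ acts faithfully on its fibers. Let $\mathcal Z$ be the normalization of the closure of this $\PP^1$-bundle. Then $\mathcal Z$ is a normal, proper Deligne--Mumford stack with trivial generic isotropy.

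An open substack of $\mathcal Z$ is the relative spectrum of the normalization of the graded algebra $\operatorname{Sym}(\mathcal M)/\mathrm{torsion}$. This normalization is again nonnegatively graded. Its part of degree $0$ is $\OO_\X$, because $\X$ is normal. Projection to degree $0$ therefore embeds $\X$ in $\mathcal Z$. A vector bundle on $\mathcal Z$ with faithful isotropy actions would restrict to such a bundle on $\X$, contrary to Theorem \ref{thm:stack}.

\vspace{1.5mm}
(2) The orbispace $\X^{\rm an}$ is compact. By \cite[Theorem 1.1]{P}, it has a continuous vector bundle of positive rank whose fibers are sums of copies of the regular representation of $\mu_n$. This gives the continuous representable map.

Now let $\E$ be a nonzero holomorphic vector bundle of weight $d$ on $\X^{\rm an}$. The bundles $F_R$ and $G$ in the proof of Lemma \ref{lem:weight} are then holomorphic bundles on the proper varieties $X$ and $T$, so they are algebraic by GAGA. The rest of that proof applies unchanged and shows that $n$ divides $d$. Hence $\mu_n$ acts trivially on every holomorphic vector bundle over $\X^{\rm an}$.
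\hfill$\Box$

\end{document}
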